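\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\df}{\operatorname{df}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{A Bessel Inequality for Sparse Regression, with Applications to Locally Decodable Codes and Graphical Model Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study what can be said about regression on $k$ out of $p$ covariates when no eigenvalue or incoherence condition is imposed. For every fixed $k$, we show that each covariate can be assigned a positive semidefinite matrix of trace $p^{o(1)}$ so that the projection onto any $k$ covariates is dominated by the sum of their matrices. This yields a Bessel inequality for sparse regressions, valid for all square-integrable random variables. As a consequence, linear locally decodable and locally correctable codes with any constant number of queries have superpolynomial length over every field of characteristic zero, and matching vector families in $\mathbb Z_q^N$ have size at most $\exp(O(N^{1-1/(4q)}))$. The construction is algorithmic. It gives a method that recovers any Gaussian graphical model of degree $d$, with nonzero partial correlations at least $\kappa$ in magnitude, from $O(\kappa^{-2}\log p)+\exp(C_d(\log\log p)^{2d})$ samples. The running time is a polynomial whose exponent does not depend on $d$, and the sample size does not depend on the condition number.
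\end{abstract}

\section{Introduction}

A standard way to estimate the graph of a Markov random field on $p$ variables is to regress each variable on all the others. When the maximum degree $d$ is small, this produces $p$ sparse regression problems. Meinshausen and B\"uhlmann \cite{MB} analyzed the method for Gaussian models. Ravikumar, Wainwright and Lafferty \cite{RWL} showed that its logistic version recovers an Ising model from order $d^3\log p$ samples. Both analyses assume that the covariates are far from linearly dependent, through a lower bound on eigenvalues and an incoherence condition. A basic question is how much of the theory survives without such assumptions.

For Ising models with bounded couplings, the assumptions have been removed \cite{Bresler,VMLC,KM,WSD}. Real-valued covariates are harder, because a few of them can cancel to arbitrary precision. Misra, Vuffray and Lokhov \cite{MVL} showed that $O(d\kappa^{-2}\log p)$ samples identify any Gaussian model whose nonzero partial correlations are at least $\kappa$ in magnitude, using a search that takes time $p^{O(d)}$. Kelner, Koehler, Meka and Moitra \cite{KKMM} gave fast algorithms for attractive and walk-summable models and left the general case open. For $k$-sparse regression, Kelner, Koehler, Meka and Rohatgi \cite{KKMR} proposed adding derived features to the covariates, and for general designs improved on exhaustive search by a polynomial factor. Chandrasekaran, Meka and Stavropoulos \cite{CMS} handled arbitrary designs when the support is random. They asked whether time $p^{o(k)}$ and $o(p)$ samples suffice for all supports.

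Sparse linear dependencies are also the subject of an old problem in coding theory. A linear locally decodable code is a design in which each of $m$ independent responses can be fitted exactly by many disjoint sets of $k$ covariates. The problem, which goes back to Katz and Trevisan \cite{KT}, is whether $p$ can be polynomial in $m$ for a constant $k$. For $k=2$ the length is exponential over every field \cite{DS}. For $k=3$ there are exponential lower bounds for locally \emph{correctable} codes over small finite fields \cite{KoM}, and a superquadratic one over the reals \cite{DSW}. To our knowledge, the previous lower bounds over the reals are polynomial for every $k\ge3$, unless the coefficients are assumed to be bounded \cite{ADSW}. The best constructions are based on matching vectors and have subexponential length \cite{Grolmusz,Efremenko}.

The main contribution of this paper is a structure theorem for arbitrary covariates (Theorem~\ref{thm:main}). It says that a basic consequence of the eigenvalue condition holds for every design, up to a factor $p^{o(1)}$. We deduce a Bessel inequality that limits how many disjoint sparse regressions can fit well, and from it a superpolynomial lower bound for codes with any constant number of queries in characteristic zero. The same construction gives estimators for sparse regression and Gaussian graphical models that need no condition on the design.

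The proof combines an algebraic identity on the lattice of subsets of the support with two known kinds of argument. The first is rescaling by a log-determinant potential, in the manner of Forster \cite{Forster}. Dvir, Saraf and Wigderson \cite{DSW} combined such a rescaling with clustering in their work on three-query codes. The second is the principle of Arora, Barak and Steurer \cite{ABS} that a graph with many large eigenvalues has a small set that expands poorly. We prove the versions that we need.

Section~\ref{sec:background} formulates the problems. Section~\ref{sec:results} states the results and proves the identity. Section~\ref{sec:construction} gives the construction, and Section~\ref{sec:estimators} analyzes the estimators. Section~\ref{sec:conclusion} lists what remains open. Two technical lemmas are proved in the appendices.

\paragraph{Notation:} We write $[k]=\{1,\dots,k\}$, $\|\cdot\|$ for the Euclidean norm, and $\preceq$ for the positive semidefinite (PSD) order. The letter $C$ denotes universal constants and $C_k$ denotes constants depending only on $k$; both may change from line to line. Throughout, $p\ge2$ and $\ell=\log\log(16p)$. Running times count arithmetic operations, comparisons, floors and elementary functions on real numbers.

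\section{Background and problem formulation}
\label{sec:background}

\subsection{Sparse projections}

Let $a_1,\dots,a_p\in\R^n$. For $S\subseteq[p]$, let $P_S$ be the orthogonal projection onto the span of $\{a_s:s\in S\}$. Suppose that the vectors have unit length and that their Gram matrix on $S$ has smallest eigenvalue at least $C_{\min}>0$, as in the dependency condition of \cite{RWL}. Then
\begin{equation}
\label{eq:eig}
P_S\preceq\frac1{C_{\min}}\sum_{s\in S}a_sa_s^T .
\end{equation}
Thus whatever a set explains can be charged to its individual members. Without the eigenvalue condition, \eqref{eq:eig} fails already for $|S|=2$, since the difference of two nearly equal covariates can be nearly orthogonal to every covariate.

\subsection{Locally decodable codes}

Vectors $a_1,\dots,a_p\in\mathbb F^m$ encode a message $x\in\mathbb F^m$ as $(a_s^Tx)_{s\le p}$. We use the standard combinatorial form of the definitions \cite{KT,DS,DSW}. The code is \emph{$(k,\delta)$-locally decodable} if for each $i\in[m]$ there are at least $\delta p$ pairwise disjoint subsets of $[p]$, of size at most $k$, each of whose vectors span the coordinate vector $e_i$. It is \emph{$(k,\delta)$-locally correctable} if the $a_s$ span $\mathbb F^m$ and the same holds with each $a_i$, $i\in[p]$, in place of $e_i$.

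A \emph{matching vector family} of size $m$ in $\mathbb Z_q^N$ is a list of pairs $(u_i,v_i)$, $i\in[m]$, such that $\ip{u_j}{v_i}=0$ in $\mathbb Z_q$ if and only if $i=j$.

\subsection{Regression and graphical model selection}

In sparse regression we know $a_1,\dots,a_p\in\R^n$ and observe
\begin{equation}
\label{eq:model}
y=v+e,\qquad v=\sum_{s=1}^pw_sa_s,\qquad e\sim N(0,\sigma^2I),
\end{equation}
where $w$ has at most $k$ nonzero entries and $\sigma>0$ is unknown. The goal is to estimate $v$. Exhaustive search attains squared error of order $\sigma^2k\log p$.

In a Gaussian graphical model we observe $n$ independent copies of $X\sim N(0,\Theta^{-1})$ in $\R^p$. The edges are the pairs $i\ne j$ with $\Theta_{ij}\neq0$, and the partial correlations are $\rho_{ij}=-\Theta_{ij}/\sqrt{\Theta_{ii}\Theta_{jj}}$. As in \cite{RWL}, the goal is to recover the edges together with their signs.

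\section{Main results and proof strategy}
\label{sec:results}

\subsection{Statement of main result}

For $k\ge2$ and a sufficiently large constant $C_k$, define
\[
H_k(p)=\exp\big(C_k(\log p)^{1-1/(2k)}\big).
\]
For fixed $k$, this quantity is $p^{o(1)}$.

\begin{theorem}
\label{thm:main}
For all $k\ge2$ and all $a_1,\dots,a_p\in\R^n$, there are PSD matrices $Q_1,\dots,Q_p$ with $\tr Q_s\le H_k(p)$ such that
\[
P_S\preceq\sum_{s\in S}Q_s\qquad\text{for every $S\subseteq[p]$ with $|S|\le k$.}
\]
\end{theorem}

The bound depends neither on $n$ nor on the conditioning of the vectors. To state its first consequence, let $R^2(Y\mid X_S)$ be the fraction of the variance of $Y$ explained by linear regression on $X_S$.

\begin{corollary}[Sparse Bessel inequality]
\label{cor:bessel}
Let $X_1,\dots,X_p$ be square-integrable random variables. Let $Y_1,\dots,Y_m$ have unit variances and covariance matrix at most $\Lambda I$. For each $i$, let $\mathcal S_i$ be a family of pairwise disjoint subsets of $[p]$ of size at most $k$. Then
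\[
\sum_{i=1}^m\sum_{S\in\mathcal S_i}R^2(Y_i\mid X_S)\le\Lambda\,p\,H_k(p).
\]
\end{corollary}

\begin{proof}
Represent the centered variables isometrically by vectors $a_s,y_i\in\R^n$. Then $\sum_iy_iy_i^T\preceq\Lambda I$. By Theorem~\ref{thm:main} and disjointness, the left side is
\[
\sum_i\sum_{S\in\mathcal S_i}y_i^TP_Sy_i\le\sum_s\sum_iy_i^TQ_sy_i\le\Lambda\sum_s\tr Q_s.\qedhere
\]
\end{proof}

\paragraph{Remarks:} For singletons, the classical Bessel inequality gives the bound $\Lambda p$. For larger sets, the elementary bound is $pk$ per response, or $p$ if one uses $R^2\le 1$. Corollary~\ref{cor:bessel} bounds the total over all responses by $\Lambda p^{1+o(1)}$.

Taking $Y_i=X_i$ gives a statement about neighborhood regression in any standardized model, discrete or continuous. Suppose that only the upper eigenvalue bound $\Lambda$ is assumed. Then an average node has at most $\Lambda H_k(p)/r$ disjoint candidate neighborhoods of size $k$ that each explain a fraction $r$ of its variance.

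\begin{corollary}[Codes]
\label{cor:codes}
Let $k\ge2$ and let $\mathbb F$ have characteristic zero.
\begin{enumerate}
\item[(a)] Every $(k,\delta)$-locally decodable or locally correctable code $a_1,\dots,a_p\in\mathbb F^m$ satisfies
\[
m\le\delta^{-1}\exp\big(C_k(\log p)^{1-1/(4k)}\big).
\]
In particular, for fixed $k$ and $\delta$, the length $p$ grows faster than every power of $m$.
\item[(b)] Every matching vector family in $\mathbb Z_q^N$ has size at most $\exp(C_qN^{1-1/(4q)})$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) A locally correctable code becomes locally decodable after a change of basis that takes $m$ independent vectors $a_i$ to $e_1,\dots,e_m$. The entries of the code generate a finitely generated field of characteristic zero, which embeds in $\mathbb C$. So we may take $\mathbb F=\mathbb C$. Identify $\mathbb C^m$ with $\R^{2m}$, and consider the $2p$ vectors $a_s$ and $\sqrt{-1}\,a_s$. Each of the orthonormal vectors $e_1,\dots,e_m$ lies in the real span of each of $\delta p$ disjoint sets of at most $2k$ of these vectors. Corollary~\ref{cor:bessel} with $\Lambda=1$ gives $m\delta p\le2pH_{2k}(2p)$.

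(b) We use the usual code associated with the family \cite{Efremenko}. Let $\zeta=e^{2\pi\sqrt{-1}/q}$, and for $x\in\mathbb Z_q^N$ put $a_x=(\zeta^{\ip{u_j}{x}})_{j\le m}$. Then
\[
\sum_{t=0}^{q-1}a_{x+tv_i}=q\,\zeta^{\ip{u_i}{x}}e_i .
\]
The cosets of the cyclic group generated by $v_i$ are disjoint and have size at most $q$. So the code is $(q,1/q)$-locally decodable with $p=q^N$, and part (a) applies.
\end{proof}

\paragraph{Remarks:} For composite $q$, the best previous bound that we know for part (b) is $\exp(O(N/\log N))$. Bhowmick, Dvir and Lovett \cite{BDL} derived it from the polynomial Freiman--Ruzsa conjecture, which has since been proved \cite{GGMT}.

Grolmusz \cite{Grolmusz} constructed matching vector families in $\mathbb Z_6^N$ of size $\exp(c\log^2N/\log\log N)$. By the proof above, $H_k(p)$ in Theorem~\ref{thm:main} therefore cannot be replaced by any power of $\log p$ when $k\ge12$.

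\subsection{Guarantees for estimation}

An estimator can afford polynomially many derived features per covariate, and with that many the loss is much smaller than $H_k(p)$.

\begin{theorem}
\label{thm:reg}
There is an algorithm with the following property. In model \eqref{eq:model} with arbitrary $a_1,\dots,a_p$, given $k$ and a number $R\ge2$ with $\max_s|w_s|\|a_s\|\le R\sigma$, it returns $\hat v$ such that
\[
\frac1n\|\hat v-v\|^2\le\frac{\sigma^2\exp(C_k\ell^k)\log^2(2n)}{n}
\]
with probability at least $1-p^{-5}$. Its running time is $C_k(np\log(2R))^C$.
\end{theorem}

\begin{theorem}
\label{thm:ggm}
Consider a Gaussian graphical model of maximum degree at most $d$, and suppose that $n\ge\exp(C_d\ell^{2d})$. Given $d$ and an upper bound $\chi$ on the condition number of $\Theta$, an algorithm with running time $C_d(np\log(2\chi))^C$ returns estimates satisfying
\[
\max_{i\ne j}|\hat\rho_{ij}-\rho_{ij}|\le C\sqrt{\frac{\log p}{n}}
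\]
with probability at least $1-1/p$. If $|\rho_{ij}|\ge\kappa$ on all edges and also $n>4C^2\kappa^{-2}\log p$, then thresholding at $\kappa/2$ recovers the signed edge set.
\end{theorem}

\paragraph{Remarks:} The numbers $R$ and $\chi$ affect only the running time, through their logarithms. The term $\kappa^{-2}\log p$ is necessary for any method \cite{WWR}. Hence Theorem~\ref{thm:ggm} is optimal up to a universal constant whenever that term is the larger one. The fit $\hat v$ need not be a sparse combination of the covariates, so the hardness results for sparse outputs \cite{ZWJ,LMW} do not apply.

\subsection{A witness for sparse projections}

Fix $k\ge2$ and put $\beta=2^{-k-1}$. A \emph{type} is a nonempty subset of $[k]$. Two types are \emph{incomparable} if neither contains the other.

Let $b_1,\dots,b_k$ be nonzero vectors and set $\Gamma_{\{j\}}=b_jb_j^T$. Choose any PSD matrix $\Gamma_A$ for each type with $|A|\ge2$. Informally, $\Gamma_A$ holds directions that the vectors indexed by $A$ have in common. Define
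\begin{equation}
\label{eq:GV}
G_A=I+\sum_{B\supsetneq A}\Gamma_B,\qquad G_A^+=G_A+\Gamma_A,\qquad V_A=G_A^{-1}-(G_A^+)^{-1}.
\end{equation}
Note that $0\preceq V_A\preceq I$. We call $(\Gamma_A)$ a \emph{witness} for $b_1,\dots,b_k$ if
\begin{equation}
\label{eq:witness}
\tr\big(V_AG^+_{A\cup A'}V_{A'}G^+_{A\cup A'}\big)\le\beta^2\qquad\text{for all incomparable $A,A'$.}
\end{equation}
The next lemma shows that these pairwise conditions control every cancellation among the $k$ vectors.

\begin{lemma}
\label{lem:witness}
If $(\Gamma_A)$ is a witness, then every $v=\sum_jw_jb_j$ with $\|w\|_\infty\le\|v\|$ satisfies
\[
vv^T\preceq2^{k+4}\|v\|^2\sum_AV_A .
\]
\end{lemma}

\begin{proof}
Define vectors by induction on the size of the type:
\[
u_{\{j\}}=w_jb_j,\qquad \xi_A=G_A^{-1}u_A,\qquad
\zeta_B=\sum_{A\subsetneq B}\xi_A,\qquad u_B=\Gamma_B\zeta_B\quad(|B|\ge2).
\]
Let $\mathcal F$ be a family of types that is closed under taking nonempty subsets. Sum the identity $u_A=\xi_A+\sum_{B\supsetneq A}\Gamma_B\xi_A$ over $A\in\mathcal F$. For each $B\in\mathcal F$ with $|B|\ge2$, the terms involving $\Gamma_B$ add up to $u_B$ and cancel against the left side. This leaves
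\begin{equation}
\label{eq:telescoping}
\sum_{j:\{j\}\in\mathcal F}w_jb_j=\sum_{A'\in\mathcal F}\Big(I+\sum_{B\supseteq A',\,B\notin\mathcal F}\Gamma_B\Big)\xi_{A'} .
\end{equation}
Taking all types gives $v=\sum_A\xi_A$. Next fix $A$ and take $\mathcal F=\{A':A'\not\supseteq A\}$. The matrix in parentheses in \eqref{eq:telescoping} is then $G^+_{A\cup A'}$, and so
\begin{equation}
\label{eq:identity}
v=g_A+\sum_{A'\text{ incomparable with }A}G^+_{A\cup A'}\,\xi_{A'},
\end{equation}
where $g_A=G_A^+\zeta_A$ if $|A|\ge2$, and $g_{\{j\}}=w_jb_j$.

We now write $\xi_A=V_Ah_A$ and set $t_A=\|V_A^{1/2}h_A\|$. If $|A|\ge2$, we can take $h_A=g_A$, because $V_AG_A^+=G_A^{-1}\Gamma_A$. In this case $\ip{\xi_A}{g_A}=t_A^2$. If $A=\{j\}$, let $\gamma=b_j^TG_A^{-1}b_j$. The Sherman--Morrison formula shows that we can take $h_A=(1+1/\gamma)w_jb_j$. In this case $t_A^2=w_j^2(1+\gamma)$ and $\ip{\xi_A}{g_A}=t_A^2-w_j^2$. In both cases,
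\[
\ip{\xi_A}{g_A}\ge t_A^2-t_A\|w\|_\infty,\qquad\|\xi_A\|\le t_A .
\]
The trace in \eqref{eq:witness} is the squared Frobenius norm of $V_A^{1/2}G^+_{A\cup A'}V_{A'}^{1/2}$. Hence $|\xi_A^TG^+_{A\cup A'}\xi_{A'}|\le\beta t_At_{A'}$ for incomparable types. Choose $A$ so that $t=t_A$ is largest, and take the inner product of \eqref{eq:identity} with $\xi_A$. We obtain
\[
t\|v\|\ge t^2-t\|w\|_\infty-2^k\beta t^2=\tfrac12t^2-t\|w\|_\infty ,
\]
so that $t\le4\|v\|$. Finally, for every $y$,
\[
\ip yv^2=\Big(\sum_Ay^TV_Ah_A\Big)^2\le2^kt^2\sum_Ay^TV_Ay.\qedhere
\]
\end{proof}

It remains to build witnesses for all $p^k$ supports at once, in such a way that each covariate takes part in only a few matrices $V_A$, each of small trace.

\section{Construction of the witnesses}
\label{sec:construction}

\begin{proposition}
\label{prop:lists}
Let $k\ge2$, $\eta\in(0,1]$ and $R\ge2$. There is a number $D$ with $\log D\le C_k(\ell/\eta^2)^{k-1}$ for which the following holds. Given nonzero $a_1,\dots,a_p\in\R^n$, a deterministic algorithm with running time $C_k(npD\log(2R))^C$ computes lists $\mathcal L_1,\dots,\mathcal L_p$ of PSD matrices such that:
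\begin{enumerate}
\item[(a)] each list has at most $C_kp^{2\eta}$ entries, and each entry has trace at most $D$;
\item[(b)] if $|S|\le k$ and $v=\sum_{s\in S}w_sa_s$ satisfies $\max_s|w_s|\|a_s\|\le R\|v\|$, then $vv^T\preceq2^{k+4}\|v\|^2V$, where $V$ is the sum of at most $2^k$ distinct entries of the lists $\mathcal L_s$, $s\in S$.
\end{enumerate}
\end{proposition}

Throughout this section we use the notation
\[
b_s=Ra_s/\|a_s\|,\qquad\eps=\eta\beta,\qquad\omega_0=(kp)^{-\eta},\qquad N=2(kp)^2 .
\]

\subsection{Key technical results}

A \emph{token} has a role $j\in[k]$, an index $s\in[p]$, a positive weight, and one label for each type $B\ni j$ with $|B|\ge2$. A \emph{configuration} is a finite set of tokens with total weight at most $kp$ and all weights at least $\omega_0$.

Tokens are grouped into \emph{cells}. A cell of type $\{j\}$ is a single token of role $j$. For $|A|\ge2$, a cell of type $A$ is a maximal set of tokens that have roles in $A$ and agree on their labels for all $B\supseteq A$. We regard the type as part of the cell. A cell $z$ of type $A$ lies in a unique cell $z^B$ of each type $B\supsetneq A$, and we write $z\prec z^B$. Let $\omega(z)$ be the total weight of $z$, and call $|A|$ the \emph{level} of $z$. Then
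\begin{equation}
\label{eq:subcells}
\sum_{z\prec y}\omega(z)\le2^k\omega(y).
\end{equation}

We attach a PSD matrix $\Gamma_z$ to each cell. For a single token with index $s$, it is always $b_sb_s^T$. Following \eqref{eq:GV}, set
\[
G_z=I+\sum_{y\succ z}\Gamma_y,\qquad G_z^+=G_z+\Gamma_z,\qquad V_z=G_z^{-1}-(G_z^+)^{-1}.
\]
Define also
\[
\df(z)=\tr(V_zG_z)=\tr\big((G_z^+)^{-1}\Gamma_z\big),\qquad
K_y(z,z')=\tr(V_zG_y^+V_{z'}G_y^+)\quad(z,z'\prec y).
\]
We have $\tr V_z\le\df(z)$, and $\df(z)\le1$ at level one. If $z\prec y$, then $G_y^+\preceq G_z$. Hence the matrix $(G_y^+)^{1/2}V_z(G_y^+)^{1/2}$ lies between $0$ and $I$ and has trace at most $\df(z)$. Since $K_y$ is the trace inner product of two such matrices, it is a PSD kernel with
\begin{equation}
\label{eq:Kbound}
0\le K_y(z,z')\le\df(z).
\end{equation}

The first lemma chooses the matrices so that their degrees of freedom $\df(z)$ are bounded and two subcells of a cell overlap little on average.

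\begin{lemma}[Balancing]
\label{lem:balance}
Let $W_2,\dots,W_k\ge1$, and define $D_1=1$ and $D_r=2^{k+4}W_rD_{r-1}^2$. For any configuration, one can compute in time $C_k(npD_k\log(2R))^C$ matrices $\Gamma_z$ such that every cell $y$ of level $r$ satisfies:
\begin{enumerate}
\item[(i)] $\df(y)\le D_r$;
\item[(ii)] $\sum_{z\prec y}\omega(z)K_y(z,z')\le\omega(y)/W_r$ for every $z'\prec y$.
\end{enumerate}
\end{lemma}

\noindent The proof is in Appendix~\ref{app:balance}. The second lemma covers the pairs that still overlap by sets in which no element is repeated too often.

\begin{lemma}[Covering]
\label{lem:cover}
For every $D\ge1$ there is $W(D)\ge1$, with $\log W(D)\le C_k\eta^{-2}\ell\log(2D)$, for which the following holds. Let $\mu$ be a measure on a finite set $\mathcal Z$ with $\mu(\mathcal Z)\le1$ and $\mu(z)\ge1/N$ for all $z$. Let $K$ be a PSD kernel on $\mathcal Z$ with $0\le K\le D$ and
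\[
\sum_z\mu(z)K(z,z')\le1/W(D)\qquad\text{for all }z'.
\]
Then one can compute in time $C_k(N/\eta)^C$ a family $\mathcal C$ of subsets of $\mathcal Z$ such that:
\begin{enumerate}
\item[(i)] any two distinct $z,z'$ with $K(z,z')>\beta^2$ lie in a common member of $\mathcal C$;
\item[(ii)] $\sum_{U\in\mathcal C:\,z\in U}\mu(U)^\eps\le4^{-k}$ for every $z$.
\end{enumerate}
\end{lemma}

\noindent The proof is in Appendix~\ref{app:cover}.

\subsection{Proof of Proposition~\ref{prop:lists}}

Take $W_r=W(D_{r-1})$ in Lemma~\ref{lem:balance}. Then $\log(2D_r)\le C_k\eta^{-2}\ell\log(2D_{r-1})$, so $D=D_k$ obeys the stated bound. Enlarging $D$ if necessary, we may assume $D\ge1/\eta$.

\paragraph{Refining a configuration:} Let $A,A'$ be incomparable types and put $B=A\cup A'$. Balance the configuration using Lemma~\ref{lem:balance}. For each cell $y$ of type $B$, let $\mathcal Z$ be the set of its subcells of types $A$ and $A'$, and put $\mu(z)=\omega(z)/(2\omega(y))$. By \eqref{eq:Kbound} and Lemma~\ref{lem:balance}, the kernel $K_y$ satisfies the hypotheses of Lemma~\ref{lem:cover} with parameter $D_{|B|-1}$. Let $\mathcal C_y$ be the resulting family.

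For a token $\tau\in y$, let $z(\tau)$ be its cell of type $A$ if its role is in $A$, and its cell of type $A'$ otherwise. Replace $\tau$ by one copy for each $U\in\mathcal C_y$ that contains $z(\tau)$. This copy has weight $\omega(\tau)\mu(U)^\eps$. Its label for $B$ is the pair $(y,U)$, and its other labels are unchanged. Tokens with roles outside $B$ are left alone. Finally, delete all tokens of weight less than $\omega_0$.

By Lemma~\ref{lem:cover}(ii), the copies of a token weigh no more in total than the token did, and $\mu(U)^\eps\le4^{-k}$. So the result is a configuration. The following two facts hold both before and after the deletion.
\begin{enumerate}
\item[(F1)] Each new cell descends from a single old cell of the same type, and weighs no more than that cell.
\item[(F2)] The new cell of type $B$ with label $(y,U)$ has weight at most $2\mu(U)\omega(y)\cdot\mu(U)^\eps\le\mu(U)\omega(y)$.
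\end{enumerate}

\paragraph{The lists:} Start with one token of weight one for every role and index, and with all labels equal. Apply every sequence of at most $J=\lfloor\eta\log(kp)/\log4^k\rfloor$ refinements. There are fewer than $4^k$ choices of $(A,A')$ at each step, so this produces at most $2(kp)^\eta$ configurations. Balance each of them. Let $\mathcal L_s$ have one entry $V_z$ for each configuration and each of its cells $z$ that contains a token with index $s$.

In any configuration, the tokens with index $s$ have total weight at most $k$, so there are at most $k(kp)^\eta$ of them. Each lies in fewer than $2^k$ cells. This proves part (a) and the bound on the running time.

\paragraph{Every support has a witness:} List $S$ as $s_1,\dots,s_k$, allowing repetitions with coefficient zero. Say that a configuration \emph{carries} $S$ if it has tokens $\tau_j$ of role $j$ and index $s_j$ such that, for every $B$, the tokens $\tau_j$ with $j\in B$ have the same label for $B$. In that case the tokens $\tau_j$, $j\in A$, lie in a common cell $z_A$ for each $A$. The initial configuration carries $S$.

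Suppose that a configuration carries $S$ and that, after balancing, $(\Gamma_{z_A})$ is not a witness for $b_{s_1},\dots,b_{s_k}$. Then $K_{z_B}(z_A,z_{A'})>\beta^2$ for some incomparable $A,A'$ with union $B$. Refine using this pair. By Lemma~\ref{lem:cover}(i), some $U\in\mathcal C_{z_B}$ contains both $z_A$ and $z_{A'}$. The copies of the tokens for this $U$ again carry $S$, provided that they are not deleted.

Suppose that we have made $i$ such steps, and consider the moment before the last deletion. Let $\mu_1,\dots,\mu_i$ be the measures of the chosen sets, and let $\Pi$ be their product. Every carrying token has weight at least $\Pi^\eps$. There are fewer than $2^k$ types, so for some $B$ the product of the $\mu_j$ over the steps with union $B$ is at most $\Pi^{2^{-k}}=\Pi^{2\beta}$. By (F1) and (F2), the carrying cell of type $B$ has weight at most $kp\,\Pi^{2\beta}$. Therefore $\Pi^\eps\le kp\,\Pi^{2\beta}$. Since $\eps\le\beta$, this gives $\Pi^\beta\ge1/(kp)$, that is,
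\[
\Pi^\eps\ge(kp)^{-\eta}=\omega_0 .
\]
So the carrying tokens are never deleted. Moreover $\Pi^\eps\le4^{-ki}$, which forces $i\le J$. Hence one of the computed configurations provides a witness for $S$. The coefficients of $v$ with respect to the $b_s$ are at most $\|v\|$ in magnitude, and part (b) follows from Lemma~\ref{lem:witness}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We may ignore zero vectors. There are finitely many sets $S$, and the span of each has a basis among its members. So there is a finite $R$ such that every vector in the span of at most $k$ of the $a_s$ has a representation as in Proposition~\ref{prop:lists}(b). Apply the proposition with this $R$ and with $\eta=\min\{1,(\log p)^{-1/(2k)}\}$, and set $Q_s=2^{k+4}\sum_{V\in\mathcal L_s}V$. Then
\[
\log\tr Q_s\le C_k+2(\log p)^{1-1/(2k)}+C_k\ell^{k-1}(1+\log p)^{1-1/k}\le C_k(\log p)^{1-1/(2k)} .
\]
Given $y$, apply part (b) to $v=P_Sy$. It gives $\|v\|^4=\ip yv^2\le\|v\|^2\sum_{s\in S}y^TQ_sy$. Since $\|v\|^2=y^TP_Sy$, the theorem follows. \qed

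\section{Analysis of the estimators}
\label{sec:estimators}

Apply Proposition~\ref{prop:lists} with $\eta=1$. Write each entry as a sum $\sum_{i\le n}f_if_i^T$ by Cholesky factorization, and collect the unit vectors $\pm f_i/\|f_i\|$ in a \emph{dictionary} $\mathcal D$ of size at most $C_knp^3$. For $v$ as in part (b), some entry satisfies $v^TVv\ge4^{-k-2}\|v\|^2$. Since $\sum_i\|f_i\|^2\le D$, we obtain
\begin{equation}
\label{eq:dictionary}
\max_{\phi\in\mathcal D}\ip\phi v\ge\|v\|/\sqrt M,\qquad M=4^{k+2}D .
\end{equation}
This is a dictionary in the sense of \cite{KKMR}. We also follow that paper in treating the current fit as an extra covariate. For $x\in\R^n$, let $\mathcal D(x)$ be the dictionary for the nonzero vectors among $a_1,\dots,a_p,x$, with sparsity $k+1$ and with $kR+1$ in place of $R$. From now on $M\le\exp(C_k\ell^k)$ refers to these dictionaries, and $N_0\le C_knp^3$ bounds their size. Because $\|x\|\le kR\sigma+\|v-x\|$, the bound \eqref{eq:dictionary} applies to $v-x$ whenever $\|v-x\|\ge\sigma$.

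\subsection{Proof of Theorem~\ref{thm:reg}}

Set $\delta=p^{-5}/7$, $B=n^{3/2}/\delta$, $J=\lceil14M\log B\rceil$ and $I_0=\lceil\log_2(2B)\rceil$. Define
\[
E=(J+1)\log\big(2N_0(I_0+1)\big)+\log(1/\delta),\qquad Q=50ME .
\]
Then $Q\le\exp(C_k\ell^k)\log^2(2n)$. Draw one uniform random number $\upsilon\in[0,1]$.

\paragraph{The fit at a given scale:} Let $\tau$ be a power of two, and put $\lambda=\tau\sqrt{2E}$ and $\Delta=n\tau/\delta$. Start from the coordinatewise rounding $x=\Delta\lfloor y/\Delta+\upsilon\rfloor$. Repeat the following step at most $J$ times.
\begin{quote}
Find $\phi\in\mathcal D(x)$ maximizing $g=\ip\phi{y-x}$. If $g\le4\lambda$, stop. Otherwise replace $x$ by $x+\alpha\phi$, where $\alpha$ is the largest of $\lambda,2\lambda,\dots,2^{I_0}\lambda$ that does not exceed $g$.
\end{quote}
Call the result $\hat v_\tau$. The rounding makes the starting point independent of the noise with high probability.

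Suppose that $\tau\ge\sigma$, and let $x^*=\Delta\lfloor v/\Delta+\upsilon\rfloor$. Then $\|v-x^*\|\le B\tau$. The starting point differs from $x^*$ with probability at most $\sum_i\mathbb E|e_i|/\Delta\le\delta\sigma/\tau$.

Let $\mathcal Y_\tau$ be the set of points that can be reached from $x^*$ by at most $J$ moves $x\mapsto x+2^i\lambda\phi$ with $0\le i\le I_0$ and $\phi\in\mathcal D(x)$. This set does not depend on $e$. Both $\mathcal Y_\tau$ and the union of the dictionaries $\mathcal D(x)$ over $x\in\mathcal Y_\tau$ have at most $\delta e^E$ elements. The dictionaries are symmetric, so $|\ip\phi e|\le\lambda$ holds for all these $\phi$ except with probability
\[
\delta\exp(E-E\tau^2/\sigma^2)\le\delta\sigma/\tau .
\]
Summing over $\tau$, both events hold at all scales $\tau\ge\sigma$ except with probability $4\delta$. We assume from now on that they hold.

Consider a step with $r=\|v-x\|\le B\tau$. If $r\ge\sigma$, then \eqref{eq:dictionary} gives $g\ge r/\sqrt M-\lambda$. So if $g\le4\lambda$, then $r\le5\lambda\sqrt M$. If instead $g>4\lambda$, then $r\ge\ip\phi{v-x}\ge3g/4>3\lambda$. It follows that $g\ge4r/(5\sqrt M)$ and $g\le2B\lambda$, so $g/2\le\alpha\le g$. Hence
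\[
\|v-x-\alpha\phi\|^2\le r^2-\alpha(3g/2-\alpha)\le r^2-g^2/4\le\Big(1-\frac1{7M}\Big)r^2 .
\]
After $J$ such steps we would have $r\le\tau$. In all cases,
\begin{equation}
\label{eq:scale}
\|\hat v_\tau-v\|^2\le Q\tau^2\quad\text{and}\quad\hat v_\tau\in\mathcal Y_\tau\qquad\text{for all }\tau\ge\sigma .
\end{equation}

\paragraph{Choice of the scale:} If $n<256Q$, return $y$. The chi-square tail bound gives $\|e\|^2\le\sigma^2(2n+3\log(1/\delta))\le1024Q\sigma^2$ except with probability $\delta$.

If $n\ge256Q$, then except with probability $3\delta$ we have
\[
\sigma\sqrt n/2\le\|e\|\le2\sigma\sqrt n\qquad\text{and}\qquad\|y\|\ge\sigma\sqrt n/2 .
\]
The last bound uses the fact that shifting a Gaussian vector can only lower the probability of a centered ball. Start with the smallest power of two $\tau\ge2\|y\|/\sqrt n$, so that $\tau\ge\sigma$. Halve $\tau$ as long as $\|y-\hat v_\tau\|\le\tau\sqrt n/8$, and return the last fit.

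By \eqref{eq:scale}, $\|\hat v_\tau-v\|\le\tau\sqrt n/16$ whenever $\tau\ge\sigma$. So when we halve, $\|e\|\le3\tau\sqrt n/16$, and therefore $\tau/2\ge\sigma$. When we stop, $\|e\|>\tau\sqrt n/16$, and therefore $\tau<32\sigma$. The initial scale is at most $4(kR+2)\sigma$, so we may cap the number of scales at $C\log(2kR)$. With probability at least $1-7\delta$, the error is at most $1024Q\sigma^2$. \qed

\medskip
We record what the proof gives for $Q'=1024Q$ and $n\ge Q'$. With probability at least $1-p^{-5}$,
\begin{equation}
\label{eq:finite}
\|\hat v-v\|^2\le Q'\sigma^2\quad\text{and}\quad\hat v\in\mathcal Y ,
\end{equation}
where $\mathcal Y=\bigcup_{\sigma\le\tau<32\sigma}\mathcal Y_\tau$ has at most $e^{Q'}$ elements and does not depend on the noise.

\subsection{Proof of Theorem~\ref{thm:ggm}}

We use the pairwise regressions of Ren, Sun, Zhang and Zhou \cite{RSZZ}. Fix $T=\{i,j\}$. Given $X_{T^c}$, the pair $X_T$ is Gaussian with mean $-\Theta_{TT}^{-1}\Theta_{TT^c}X_{T^c}$ and covariance $\Theta_{TT}^{-1}$. Condition on the data columns in $T^c$, and pad them with two zero columns. Then columns $i$ and $j$ follow model \eqref{eq:model} with $k=2d$. Their noise vectors $e_i,e_j$ have coordinatewise variances $\sigma_i^2,\sigma_j^2$ and correlation $\rho_{ij}$.

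Let $\lambda_-$ and $\lambda_+$ be the extreme eigenvalues of $\Theta^{-1}$. The noise variances are at least $\lambda_-$, and the regression vectors have squared norm at most $\lambda_+/\lambda_-$. Except with probability $p^{-4}$, all data columns have squared norm at most $4n\lambda_+$. So we may take $R=2\sqrt n\,\chi$.

Run the algorithm of Theorem~\ref{thm:reg} on both columns. Let $\hat e_i,\hat e_j$ be the residuals, and put
\[
\hat\rho_{ij}=\frac{\ip{\hat e_i}{\hat e_j}}{\|\hat e_i\|\,\|\hat e_j\|}.
\]
Let $s,t\in T$. The set $\mathcal Y$ in \eqref{eq:finite} for column $s$ is independent of $e_t$. A union bound over this set shows that, on the event \eqref{eq:finite} and except with probability $2e^{-Q'}\le p^{-5}$,
\[
|\ip{\hat v_s-v_s}{e_t}|\le2\sqrt{Q'}\,\sigma_t\|\hat v_s-v_s\|\le2Q'\sigma_s\sigma_t .
\]
Consequently $|\ip{\hat e_s}{\hat e_t}-\ip{e_s}{e_t}|\le5Q'\sigma_s\sigma_t$. By Bernstein's inequality, except with probability $p^{-5}$, all the quantities $\ip{e_s}{e_t}/(n\sigma_s\sigma_t)$ are within $C\sqrt{\log p/n}$ of their means. The assumption on $n$ ensures that $Q'\le\sqrt n$ and that $\log p/n$ is small. Hence $|\hat\rho_{ij}-\rho_{ij}|\le C\sqrt{\log p/n}$. A union bound over the pairs completes the proof. \qed

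\section{Conclusion}
\label{sec:conclusion}

We have shown that for fixed sparsity, every design satisfies a substitute for the eigenvalue condition with a subpolynomial loss. This bounds the redundancy of sparse regressions, gives superpolynomial lower bounds for constant-query linear codes in characteristic zero, and leads to estimators that need no assumption on the design.

Several questions remain. The optimal $H_k(p)$ lies, for $k\ge12$, between a quasi-polynomial in $\log p$ and $\exp(C_k(\log p)^{1-1/(2k)})$, and we do not determine it. The argument relies on positive semidefinite matrices and says nothing about codes over a fixed finite field. We have not shown that $O_d(\kappa^{-2}\log p)$ samples, or even a power of $\log p$, suffice for Gaussian models in fixed polynomial time. Our constants grow rapidly with the sparsity, and the algorithms are not practical as stated. Finally, the sharp threshold for $\ell_1$-regularized logistic regression conjectured in \cite{RWL} is a separate question that we do not address.

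\appendix

\section{Proof of Lemma~\ref{lem:balance}}
\label{app:balance}

Put $c_1=1$ and $c_r=c_{r-1}/(4W_rD_{r-1})$. Then $c_r$ is decreasing, $c_rD_r=2^{k+2}c_{r-1}D_{r-1}$, and $c_k\ge1/D_k$. Write $c(z)=c_r$ for a cell of level $r$, and define
\[
\Psi=\sum_zc(z)\,\omega(z)\,\psi_z(G_z),\qquad\psi_z(G)=\log\det(G+\Gamma_z)-\log\det G .
\]
Each $\psi_z$ is nonnegative and nonincreasing in the PSD order. Start with $\Gamma_z=0$ at all levels above one, so that $\Psi\le kp\log(1+R^2)$. We show that if (i) or (ii) fails, then a simple update lowers $\Psi$ by at least $\omega_0/D_k$. A configuration has at most $2^k(kp)^2$ cells, so this proves the lemma. Note that a change in $\Gamma_y$ affects only the terms of $y$ and of the cells $z\prec y$.

\paragraph{If (i) fails:} Take a violating cell $y$ of the lowest level $r$. Then $r\ge2$. Replace $\Gamma_y$ by $\Gamma_y/2$. By concavity of $\log\det$, the quantity $\log\det G_y^+$ falls by at least $\df(y)/2>D_r/2$.

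For $z\prec y$, the new $G_z$ is at least half of the old one. Let $\gamma_i$ be the eigenvalues of $G_z^{-1}\Gamma_z$. Then $\psi_z(G_z)$ rises by at most
\[
\psi_z(G_z/2)-\psi_z(G_z)=\sum_i\log\frac{1+2\gamma_i}{1+\gamma_i}\le\sum_i\frac{\gamma_i}{1+\gamma_i}=\df(z).
\]
All cells below level $r$ satisfy (i). By \eqref{eq:subcells}, $\Psi$ therefore falls by at least
\[
\omega(y)\big(c_rD_r/2-2^kc_{r-1}D_{r-1}\big)=2^kc_{r-1}D_{r-1}\,\omega(y)\ge\omega_0 .
\]

\paragraph{If (i) holds and (ii) fails:} Let $y$, of level $r$, and $z'\prec y$ violate (ii). Add $F=G_y^+V_{z'}G_y^+$ to $\Gamma_y$. Note that $0\preceq F\preceq G_y^+$. The quantity $\log\det G_y^+$ rises by at most $\tr(V_{z'}G_y^+)\le D_{r-1}$.

For $z\prec y$, put $Z=F^{1/2}G_z^{-1}F^{1/2}$ and $Z'=F^{1/2}(G_z^+)^{-1}F^{1/2}$. Then $0\preceq Z'\preceq Z\preceq I$, and concavity gives
\begin{align*}
\psi_z(G_z)-\psi_z(G_z+F)&=\log\det(I+Z)-\log\det(I+Z')\\
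&\ge\tr\big((I+Z)^{-1}(Z-Z')\big)\ge\tfrac12\tr(V_zF)=\tfrac12K_y(z,z').
\end{align*}
Since (ii) fails, $\Psi$ falls by at least
\[
\omega(y)\Big(\frac{c_{r-1}}{2W_r}-c_rD_{r-1}\Big)=c_rD_{r-1}\,\omega(y)\ge\omega_0/D_k.\qquad\qed
\]

\section{Proof of Lemma~\ref{lem:cover}}
\label{app:cover}

Let $T$ be the smallest positive even integer with $(1+\eps/2)^T\ge\log_2(2N)$, so that $T\le C_k\ell/\eta$. Define
\[
L=2\cdot4^k(1+\log N),\qquad\theta=(2L)^{1/\eps},\qquad\gamma=\Big(\frac{\beta^2}{8D}\Big)^T,\qquad h=\Big(\frac{32LT}{\gamma}\Big)^{2/\eps},
\]
and $W=W(D)=4h\theta/\gamma$. Then $\log W\le C_k\eta^{-2}\ell\log(2D)$. Join two distinct points $z,z'$ by an edge if $K(z,z')>\beta^2$.

\subsection{Finding one set}

Consider any nonempty set of these edges. Let $\nu$ be the uniform distribution on the corresponding ordered pairs, and let $\pi$ be its marginal. We claim that one can find $U\subseteq\mathcal Z$ with
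\begin{equation}
\label{eq:dense}
\nu(U\times U)>L\,\mu(U)^\eps\,\pi(U).
\end{equation}
Put $\varsigma=(\pi+\mu)/2$, so that $\varsigma(\mathcal Z)\le1$ and $\varsigma(z)\ge1/(2N)$. Define
\[
(\mathsf Pf)(z)=\frac1{2\varsigma(z)}\sum_{z'}\nu(z,z')f(z').
\]
This operator is self-adjoint on $L^2(\varsigma)$, preserves nonnegativity, and satisfies $\mathsf P1\le1$. In particular, it does not increase the integral of a nonnegative function.

For $z\in\mathcal Z$ and $0\le i\le T$, let $f_i^z=\mathsf P^i(1_{\{z\}}/\varsigma(z))$ and $h_i=h^{(1+\eps/2)^{T-i}}$. The algorithm tests the sets
\[
U_*=\{\pi>\theta\mu\},\qquad U_i^z=\{f_i^z>h_{i+1}\}\cup\{f_{i+1}^z>h_{i+1}\}\quad(z\in\mathcal Z,\ 0\le i<T).
\]
Suppose that none of them satisfies \eqref{eq:dense}. We derive contradictory bounds on the correlation that survives $T$ steps of $\mathsf P$.

\paragraph{Lower bound:} Since $\mu(U_*)\le1/\theta$, we have $\nu(U_*\times U_*)\le L\theta^{-\eps}=1/2$. So the complement $O$ of $U_*$ has $\pi(O)\ge1/4$. Write $K(z,z')=\ip{\Phi(z)}{\Phi(z')}$ for a vector-valued function $\Phi$, and put $\Phi'=\Phi1_O$. Both functions have squared norm at most $D$ in $L^2(\varsigma)$, and
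\[
\ip{\mathsf P\Phi'}{\Phi}_\varsigma=\frac12\sum_{z\in O,\,z'}\nu(z,z')K(z,z')\ge\beta^2/8 .
\]
Hence $\|\mathsf P\Phi'\|_\varsigma\ge\beta^2/(8\sqrt D)$. Since $T$ is even, Jensen's inequality for the spectral measure of $\Phi'$ gives
\begin{equation}
\label{eq:lower}
\ip{\Phi'}{\mathsf P^T\Phi'}_\varsigma\ge\frac{\|\mathsf P\Phi'\|_\varsigma^T}{\|\Phi'\|_\varsigma^{T-2}}\ge D\gamma .
\end{equation}

\paragraph{Upper bound:} Fix $z$ and drop it from the notation. Let $x_i=\int(f_i-h_i)_+\,d\varsigma$. Since $h_0\ge2N$, we have $x_0=0$. Markov's inequality gives $\varsigma(U_i)\le2/h_{i+1}$. As \eqref{eq:dense} fails for $U_i$,
\[
\nu(U_i\times U_i)\le L\big(2\varsigma(U_i)\big)^{1+\eps}\le16L\,h_{i+1}^{-1-\eps}.
\]
We have the pointwise bound $f_i\le h_{i+1}+h_i1_{U_i}+(f_i-h_i)_+$. Apply $\mathsf P$, subtract $h_{i+1}$, and integrate over $\{f_{i+1}>h_{i+1}\}\subseteq U_i$. Using $h_i=h_{i+1}^{1+\eps/2}$, we get
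\[
x_{i+1}\le x_i+\tfrac12h_i\,\nu(U_i\times U_i)\le x_i+8L\,h_{i+1}^{-\eps/2}.
\]
Therefore $x_T\le8LTh^{-\eps/2}=\gamma/4$. On $O$ we have $\varsigma\le\theta\mu$. Now use $f_T^z\le h+(f_T^z-h)_+$ together with the hypotheses on $K$:
\[
\ip{\Phi'}{\mathsf P^T\Phi'}_\varsigma=\sum_{z,z'\in O}\varsigma(z)\varsigma(z')f_T^z(z')K(z,z')\le\frac{h\theta}{W}+\frac{D\gamma}4\le\frac{D\gamma}2 .
\]
This contradicts \eqref{eq:lower}, and the claim follows.

\subsection{Covering all edges}

Start with all the edges. While some remain, find a set $U$ satisfying \eqref{eq:dense} for the remaining graph, and put $\varphi=L\mu(U)^\eps/2$. Inequality \eqref{eq:dense} says that the number of edges inside $U$ exceeds $\varphi\sum_{z\in U}\deg(z)$, where degrees refer to the remaining graph.

Repeatedly remove from $U$ any point $z$ that has at most $\varphi\deg(z)$ neighbors in $U$, keeping $\varphi$ fixed. Each removal preserves the strict inequality. So we end with a nonempty set $U'$ in which every point $z$ has more than $\varphi\deg(z)$ neighbors, and $\varphi\ge L\mu(U')^\eps/2$. Add $U'$ to $\mathcal C$, and delete the edges inside it.

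The process ends after at most $N^2$ rounds, and then (i) holds. Each time a point belongs to the chosen set $U'$, it loses at least a fraction $L\mu(U')^\eps/2$ of its remaining edges. Its initial degree is less than $N$, so these fractions sum to at most $\sum_{j\le N}1/j\le1+\log N$. Hence
\[
\sum_{U'\in\mathcal C:\,z\in U'}\mu(U')^\eps\le\frac{2(1+\log N)}{L}=4^{-k},
\]
which is (ii). \qed

\end{document}
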